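# Unbounded Sobolev orbits for the quartic KdV equation on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\kappa\in\mathbb R$ and $1<s<4/3$, the equation $u_t+u_{xxx}+(\kappa u^2+u^4)_x=0$ on the circle has solutions with arbitrarily small $H^s$ data whose $H^s$ norm is unbounded in time. The solutions are limits of KAM tori of increasing dimension. Each torus adds to the previous one a high-frequency packet that beats along a long chain of five-wave resonances.

## 1. Introduction

Erdoğan, Tzirakis and Zharnitsky [ETZ] showed that high-frequency solutions of the periodic KdV equation evolve almost linearly for a long time. Their proof uses normal forms and not integrability. This raises a basic question: without integrability, does dispersion prevent the transfer of energy to high frequencies forever? We show that it does not for

$$u_t+u_{xxx}+\partial_x(\kappa u^2+u^4)=0,\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z,\quad u\in\mathbb R. \tag{1}$$

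Mass and energy bound the $H^1$ norm. Equation (1) is globally well posed in $H^s$ for $s\ge1$, with continuous dependence on the data ([CKSTT1], [OS, Theorem 1]).

**Theorem 1.** *Let $\kappa\in\mathbb R$ and $1<s<4/3$. There are mean-zero data $u_0\in H^s(\mathbb T)$ of arbitrarily small norm whose solutions of (1) satisfy*
$$\limsup_{t\to\pm\infty}\|u(t)\|_{H^s}=\infty,\qquad \liminf_{t\to\pm\infty}\|u(t)-u_0\|_{H^s}=0 .$$

By an affine change of $u$ and a moving frame, $u_t+u_{xxx}+f(u)_x=0$ therefore has unbounded $H^s$ orbits for every real polynomial $f$ of degree four. This includes $v_t=6vv_x-v_{xxx}+c(v^4)_x$ for every $c\neq0$. For $c=0$ all $H^s$ orbits are bounded [KST].

**Theorem 2.** *Let $\kappa=0$. For every $s>1$ and $\delta,M>0$, equation (1) has an analytic quasi-periodic solution with $\|u(0)\|_{H^s}<\delta$ and $\sup_t\|u(t)\|_{H^s}>M$.*

### Previous results

Bourgain [B] asked whether Hamiltonian PDEs on tori have unbounded Sobolev orbits. For periodic generalized KdV equations the known results are upper bounds.

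- Oh and Stefanov [OS] proved $\|u(t)\|_{H^s}\lesssim\langle t\rangle^{s-1+}$.
- Planchon, Tzvetkov and Visciglia [PTV] improved the exponent to $\frac{s-1}2+$ for integer $s$. They posed the problem of constructing unbounded orbits, in the defocusing case.
- Bernier and Grébert [BG] proved long-time stability for typical small smooth data.

To our knowledge, even growth by an arbitrarily large finite factor was unknown for every polynomial nonlinearity.

For the cubic Schrödinger equation on $\mathbb T^2$, arbitrarily large finite growth was proved in [CKSTT2] and quantified in [GK]. Unbounded orbits were found for modified nonlinearities [H], on $\mathbb R\times\mathbb T^2$ [HPTV], and recently on $\mathbb T^2$ itself by Chen [C1]. On the circle they are known for the Szegő equation [GG] and the half-wave equation [C2], which are not dispersive. Finite growth is known for a quasilinear fractional Schrödinger equation [MM].

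Theorem 1 appears to be the first such result for a local semilinear dispersive equation on the circle. It gives no growth rate. Unbounded orbits for $s\ge4/3$, or with smooth data, remain open.

### Strategy

As in [CKSTT2], we dilate a finite resonant set by a large factor $p$. A packet of amplitude $p^{-s}$ on this set exchanges energy at the rate $p^{1-3s}$. We prove a sharp form of near-linear dynamics: in a moving frame, a quasi-periodic background shifts the packet's frequencies by only $O(p^{-3})$. The exchange therefore survives when $s<4/3$.

Chen [C1] also adds transfers one at a time, on backgrounds that lie in an integrable subsystem. No such subsystem is available here. We instead show that the background and the packet together lie on a new reducible invariant torus, so that the step can be repeated.

KAM tori built on beating orbits appear in [HP], towers of tori in [BGR], and the concluding Baire argument in [H, GG]. Transfer along a chain with weak end bonds is an idea from quantum state transfer [W].

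## 2. Good tori

Write $[f]$ for the mean in $x$, and put $\mathsf d=-i\partial_x$. All solutions have mean zero. If $v$ solves
$$-i\partial_tv=X(v):=\mathsf d^3v-\mathsf dN(v),\qquad N(v)=\kappa v^2+v^4-4[v^3]v, \tag{2}$$
then $v(t,x-4\int_0^t[v^3])$ solves (1). This is the gauge used in [CKSTT1]. We have
$$N'(u)h=V(u)h-12[u^2h]u,\qquad V(u)=2\kappa u+4u^3-4[u^3],\qquad [V(u)]=0 .$$

**Matrices.** Fix $d\ge0$ and $\mathbf n\in\mathbb Z^d$. Every index $j$ below carries an integer *momentum* $\pi_j$. A Fourier index $n$ has momentum $n$. We use matrices $M(\theta)=\sum_{\ell\in\mathbb Z^d}M(\ell)e^{i\ell\cdot\theta}$ such that $M_{jk}(\ell)=0$ unless $\pi_j=\pi_k+\ell\cdot\mathbf n$. A function $e^{iPx}F(\theta+\mathbf nx)$ is said to have momentum $P$, and is regarded as a single column.

Put $q_{jk}=1$ if $\pi_j=\pi_k$, and $q_{jk}=\max(|\pi_j|,|\pi_k|)$ otherwise. Define
$$\|M\|^{\pm}_\sigma=\sup_k\sum_{j,\ell}e^{\sigma|\ell|}q_{jk}^{\pm1}|M_{jk}(\ell)|,$$
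and define $\|M\|_\sigma$ in the same way without the factor $q_{jk}^{\pm1}$. The last norm is submultiplicative. Since $q_{jk}\le\max(q_{jl},q_{lk})$,
$$\|MM'\|^+\le\|M\|^+\|M'\|+\|M\|\,\|M'\|^+,\qquad \|MM'\|^-,\ \|M'M\|^-\le\|M\|^+\|M'\|^-. \tag{3}$$
If $[G]=0$, the operator $h\mapsto\mathsf d(Gh)$ has $\|\cdot\|^-$ norm at most $\|G\|$. Hence
$$\|X'(u+h)-X'(u)\|^-\le C(1+\|u\|^++\|h\|^+)^2\|h\|^+. \tag{4}$$

**Indices and symmetries.** Frames are indexed by $\mathcal T\cup\mathcal E\cup\mathcal N$, where:

- $\mathcal T$ consists of $d$ angle indices and $d$ action indices, all of momentum $0$;
- $\mathcal E$ is a finite set of indices of momentum $0$;
- $\mathcal N=-\mathcal N$ is a cofinite subset of $\mathbb Z\setminus\{0\}$, with $\pi_n=n$.

There are two commuting involutions $j\mapsto-j$ and $j\mapsto\bar j$. Both fix $\mathcal T$ pointwise and preserve $\mathcal E$. On integer indices they are negation and the identity.

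Put $M^*_{jk}(\ell)=\pm M_{-j,-k}(-\ell)$, with the minus sign when exactly one of $j,k$ is an angle index. Call $M$ *real* if $M_{\bar j\bar k}(\ell)=\overline{M_{jk}(\ell)}$. A real function with $u^*=u$ is real-valued and even in $(\theta,x)$. Reversibility of (2) reads $X(u)^*=-X(u^*)$.

**Definition.** A *framed torus* with frequency $\omega$ is a real triple $(u,\Phi,\Omega)$ with the following properties.

- The function $u=u^*$ has momentum $0$ and mean zero.
- The matrix $\Phi=\Phi^*$ is invertible. Its rows are indexed by $\mathbb Z\setminus\{0\}$, and its columns $\phi_k$ by $\mathcal T\cup\mathcal E\cup\mathcal N$. The angle columns are $-i\partial_{\theta_a}u$.
- The matrix $\Omega=-\Omega^*$ is constant. It is diagonal on $\mathcal E\cup\mathcal N$, with entries $\Omega_k$. It sends each action basis vector to the corresponding angle vector, and annihilates the angle vectors.

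With $\mathcal D=-i\omega\cdot\partial_\theta$, its *errors* are
$$E=\mathcal Du-X(u),\qquad \mathcal R=\mathcal D\Phi+\Phi\Omega-X'(u)\Phi .$$
Introduce an index $0$ with $\pi_0=\Omega_0=0$, which stands for all of $\mathcal T$. The *divisors* are the numbers
$$\ell\cdot\omega+\Omega_k-\Omega_j,\qquad j,k\in\{0\}\cup\mathcal E\cup\mathcal N,\quad \pi_j=\pi_k+\ell\cdot\mathbf n,\quad(\ell,j)\ne(0,k),$$
together with the numbers $\ell\cdot\omega-r$, where $\ell\ne0$ and $r\in\mathbb Z$.

The torus is *good* if:

- $E=0$ and $\mathcal R=0$;
- $\|u\|^+_\sigma$, $\|\Phi^{\pm1}\|^+_\sigma$ and $\sup_k|\Omega_k-\pi_k^3|$ are finite for some $\sigma>0$;
- all divisors have modulus at least $\gamma\langle\ell\rangle^{-\tau}$ for some $\gamma,\tau>0$.

The zero solution is a good torus, with $d=0$, $\Phi=I$ and $\Omega_n=n^3$.

**Proposition 3.** *Let $1<s<4/3$, let $u$ be a good torus, and let $\delta,M>0$. There is a good torus $u'$ with*
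$$\|u'(0,\cdot)-u(0,\cdot)\|_{H^s}<\delta,\qquad\max_{\theta'}\|u'(\theta',\cdot)\|_{H^s}>M .$$

*Proof of Theorem 1.* Let $\mathcal S$ be the closure in $H^s$ of the data $u(0,\cdot)$ of all good tori. It contains $0$. A good torus gives the solution $u(\omega t,x-ct-\beta(\omega t))$ of (1), where $\beta$ is analytic because $\omega$ is Diophantine. This solution is quasi-periodic, hence recurrent. Also $\{\omega t:t>0\}$ is dense in $\mathbb T^d$.

By continuous dependence and Proposition 3, for each $M\in\mathbb N$ the sets
$$\Big\{u_0:\sup_{t>0}\|u(t)\|_{H^s}>M\Big\},\qquad\Big\{u_0:\inf_{t>M}\|u(t)-u_0\|_{H^s}<1/M\Big\}$$
are open and dense in $\mathcal S$. By Baire's theorem their intersection is dense in $\mathcal S$. Data in $\mathcal S$ are even, so $u(-t,-x)=u(t,x)$, which covers negative times. ∎

The rest of the paper proves Proposition 3 and Theorem 2.

## 3. From approximate tori to good tori

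The following is a Newton scheme with simultaneous reduction, in the tradition of [KP]. We need its constants to be polynomial in the data.

**Proposition 4.** *Let $d\geq1$, let $b\ge b_0(d)$, and let $B$ be sufficiently large. Consider framed tori that depend holomorphically on their frequency $\omega$ in a polydisc $|\omega-\omega_0|<1/B$ with real center. Reality is required only for real $\omega$. Suppose that, with $\sigma=1/B$,*
$$|\mathbf n|,\ |\omega_0|,\ |\mathcal E|,\ \|u\|_\sigma^+,\ \|\Phi^{\pm1}\|_\sigma^+,\ \sup_k|\Omega_k-\pi_k^3|\le B,\qquad\|E\|_\sigma^-,\ \|\mathcal R\|^-_\sigma\le B^{-10b}, \tag{5}$$
*and that every divisor $\delta$ satisfies*
$$|\delta(\omega_0)|+|\nabla\delta(\omega_0)|_\infty\ge1/B. \tag{6}$$
*Then for some real $\omega$ in the polydisc there is a good torus $u_\infty$ with $\|u_\infty-u(\omega)\|^+_{\sigma/2}\le B^{-b}$.*

*Proof.* Constants depend only on $d$. Put $K_0=B^{10}$, $K_{i+1}=K_i^{3/2}$ and $\sigma_i=(1+2^{-i})\sigma/2$. At step $i$ write $K=K_i$. We assume that we have framed tori on a polydisc $\mathcal O_i$ with real center and radius $K^{-a}$, such that:

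- the first bounds in (5) hold with $2B$ and $\sigma_i$;
- the errors are at most $\epsilon=K^{-b}$;
- the $\Omega_k$ are within $B^{-2}$ of the original ones in $C^1(\mathcal O_i)$.

*Choice of frequency.* By Cauchy's estimates, the gradient of each original divisor varies by $O(B^{-2})$ on $\mathcal O_0$. By (6), each current divisor is therefore of one of two kinds. Either it has modulus at least $1/(4B)$ on $\mathcal O_i$, or one of its partial derivatives is within $O(B^{-2})$ of a constant of modulus at least $1/(2B)$.

Consider $|\ell|\le K$. If $q_{jk}\ge K^2$, then $|\delta|\ge q_{jk}^2/2$, because $|\pi_j^3-\pi_k^3|\ge\frac34q_{jk}^2$. All divisors with $j=k$ equal $\ell\cdot\omega$. So at most $K^{C_1}$ distinct divisors can have modulus less than $1$.

The real points of $\mathcal O_i$ at which one of these is less than $K^{-a-C_1-2}$ in modulus have relative measure $O(BK^{-2})$. Center $\mathcal O_{i+1}$ at a real point of $\frac12\mathcal O_i$ outside this set, and take $a=2C_1+8$. Then on $2\mathcal O_{i+1}$ all divisors with $|\ell|\le K$ satisfy $|\delta|\ge K^{-2a}$, and those of the first kind in the definition satisfy
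$$|\delta|\ge K^{-C}q_{jk}^2. \tag{7}$$

*Linear equations.* Let $f=-f^*$ be a column of momentum $0$, and let $f_{\le K}$ be its truncation to $|\ell|\le K$. Its action components have zero average in $\theta$. So $(\mathcal D-\Omega)c=f_{\le K}$ has a unique solution whose angle components have zero average: the angle averages of $f$ are matched by the action averages of $c$.

For $k\in\mathcal E\cup\mathcal N$ and $f$ of momentum $\pi_k$, the equation $(\mathcal D+\Omega_k-\Omega)c+\lambda_ke_k=f_{\le K}$ has a unique solution $(c,\lambda_k)$ with $c_k(0)=0$. By (7), in both cases $\|c\|^++|\lambda_k|\le K^C\|f\|^-$.

*Newton step.* Solve $(\mathcal D-\Omega)c=-(\Phi^{-1}E)_{\le K}$, and put $h=\Phi c$ and $u_+=u+h$. Then
$$E_+=\Phi(\Phi^{-1}E)_{>K}+\mathcal Rc-\big(X(u+h)-X(u)-X'(u)h\big).$$
Put $F=\Phi^{-1}\big(\mathcal R-(X'(u_+)-X'(u))\Phi\big)$. By (3) and (4), $\|F\|^-\le K^C\epsilon$. For $\Phi_+=\Phi(1+\Gamma)$ and $\Omega_+=\Omega+\lambda$, direct computation gives
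$$\mathcal R_+=\Phi\big(F+\lambda+\mathcal D\Gamma+\Gamma\Omega-\Omega\Gamma+F\Gamma+\Gamma\lambda\big).$$

Choose the angle columns $\Gamma_{\rm ang}=\Phi^{-1}(-i\partial_\theta h)$. Then the angle columns of $\Phi_+$ are $-i\partial_\theta u_+$, and those of $\mathcal R_+$ are $-i\partial_\theta E_+$. Determine the other columns from
$$(\mathcal D-\Omega)\Gamma_{\rm act}=-(F_{\rm act}+\Gamma_{\rm ang})_{\le K},\qquad(\mathcal D+\Omega_k-\Omega)\Gamma_k+\lambda_ke_k=-(F_k)_{\le K}.$$
These choices preserve both symmetries. At width $\sigma_{i+1}$ the corrections are at most $K^C\epsilon$. The new errors are at most $K^C(\epsilon^2+e^{-\sqrt K})\le K_{i+1}^{-b}$ if $b$ is large. Cauchy's estimate on $2\mathcal O_{i+1}$ bounds $\lambda$ in $C^1(\mathcal O_{i+1})$ by $K^C\epsilon$. The corrections are summable, which closes the induction.

At the common point of the polydiscs the iteration converges to a framed torus with zero errors. Given $\ell$, use the first $i$ with $K_i\ge|\ell|$. Later corrections are much smaller than $K_i^{-2a}$, so the limiting divisors are at least $\gamma\langle\ell\rangle^{-3a}$. ∎

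## 4. A beating chain of resonances

A *chain* consists of numbers $n_0,\dots,n_J>0$ and $m_{jr}\ne0$, for $1\le j\le J$ and $1\le r\le3$, such that each quintuple
$$Q_j=(n_{j-1},-n_j,m_{j1},m_{j2},m_{j3})$$
has zero sum and zero sum of cubes. Let $\Lambda$ consist of these numbers and their negatives, regarded as distinct labels. The *resonant system* is
$$-i\dot\zeta_a=-a\,\frac{\partial\mathcal H}{\partial\zeta_{-a}},\qquad\mathcal H=24\sum_{j,\pm}\ \prod_{a\in\pm Q_j}\zeta_a,\qquad\zeta_{-a}=\bar\zeta_a . \tag{8}$$

Substitute
$$\zeta_{m_{jr}}=-\sqrt{|m_{jr}|I_{jr}}\,e^{i\vartheta_{jr}},\qquad\zeta_{n_j}=-\sqrt{n_j}\,w_j\exp\Big(i\sum_{l\le j}\sum_r\vartheta_{lr}\Big).$$
Put $P_j=\sum_{l\ge j}|w_l|^2$ and $\varsigma_{jr}=\operatorname{sgn}m_{jr}$. The quantities $K_{jr}=I_{jr}+\varsigma_{jr}P_j$ and $K_0=P_0$ are conserved. System (8) becomes $-i\dot w=\partial_{\bar w}h$ and $\dot\vartheta_{jr}=\varsigma_{jr}\partial_{K_{jr}}h$, where
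$$h=\sum_j2g_j\operatorname{Re}(\bar w_{j-1}w_j),\qquad g_j=\gamma_j\prod_r(K_{jr}-\varsigma_{jr}P_j)^{1/2},\qquad\gamma_j=24\prod_{a\in Q_j}|a|^{1/2}.$$

Let $\vartheta_0=\arg w_0$. The *reduced variables* are
$$K=(K_{jr}),\quad K_0,\quad P=|w_J|^2,\quad\psi=\arg(w_J/w_0),\quad v=e^{-i\vartheta_0}(w_1,\dots,w_{J-1}).$$
They satisfy an autonomous system that is reversible under $(\psi,v)\mapsto(-\psi,\bar v)$. So an orbit that meets $\Sigma=\{\psi=0,\ \operatorname{Im}v=0\}$ twice is periodic.

Call a periodic orbit *regular* if $I_{jr}$, $w_0$ and $w_J$ do not vanish on it and the following conditions hold.

**(R1)** It lies in $\Sigma$ at time $0$ and after half a period, and it crosses $\psi=0$ transversally at both times. The derivative of $\operatorname{Im}v$ at the second crossing with respect to the real initial value of $v$ is invertible.

By (R1), the orbit belongs to an analytic family of such orbits, parametrized by $\xi=(K,K_0,P(0))\in\mathbb R^{3J+2}$.

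**(R2)** The mean rates of $\vartheta_{jr}$ and $\vartheta_0$, together with $2\pi/\text{period}$, form a local diffeomorphism $\xi\mapsto\omega_{\rm res}(\xi)$.

**(R3)** The orbit has $2J-2$ distinct nonreal Floquet multipliers.

Regular orbits persist under small changes of the chain.

**Lemma 5.** *For every $s>1$ and $M>0$ there is a chain with a regular orbit on which $\sum_a|a|^{2s}|\zeta_a|^2$ reaches $M$ times its initial value.*

*Proof.* **Step 1: the chain.** Take $\eta$ small and $J\equiv1\pmod 4$ with $J\gg1/\eta$. Let $n_1=\eta,\dots,n_{J-1}=1$ be equally spaced. A quintuple $(n,-n-k,-m,-m',m+m'+k)$ has zero sum of cubes exactly when
$$(m+m')(m+k)(m'+k)=kn(n+k). \tag{9}$$
At each step $k=n_j-n_{j-1}$ use the solution with $m=m'>0$. Then $|m_{jr}|\le CJ^{-1/3}$. Letting the first and last steps tend to $0$ realizes all small values of $\gamma_1$ and $\gamma_J$.

Take $K_{Jr}=2$ and $K_{jr}=1/\lambda$ for $j<J$, with $\lambda\in[\frac14,\frac12]$. Put $\mathsf g(P)=(1+P)\sqrt{1-P}$. After multiplying $h$ by $\lambda^{3/2}$, we can arrange
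$$g_1=\sqrt\epsilon\,\mathsf g(\lambda P_1),\qquad g_j=\gamma_j\,\mathsf g(\lambda P_j)\quad(1<j<J),\qquad g_J=\sqrt\epsilon\,\mathsf g(P/2),$$
for any small $\epsilon>0$. These formulas are analytic for $0\le\lambda\le\frac12$.

Write $(w_1,\dots,w_{J-1})=\sqrt\epsilon\,z$ and use the time $\epsilon t$. Then
$$-i\dot z=\epsilon^{-1}\big(\mathsf g(\lambda P)\mathcal Jz+b\big)+O(1),\qquad b=\mathsf g(\lambda P)w_0e_1+\mathsf g(P/2)w_Je_{J-1}.$$
Up to $O(\epsilon)$, the pair $(w_0,w_J)$ follows the Hamiltonian $\mathsf g(\lambda P)\langle\mathcal Jz,z\rangle+2\operatorname{Re}\langle b,z\rangle$. All remainders are analytic.

Here $\mathcal J$ is the Jacobi matrix with zero diagonal and off-diagonal entries $\gamma_2,\dots,\gamma_{J-1}$. It has even size, so its eigenvalues $\mu$ are simple and nonzero. Its real unit eigenvectors can be chosen with $f_{-\mu}(l)=(-1)^lf_\mu(l)$.

**Step 2: the limit system.** Eliminating $z$ at the critical point gives
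$$h_0=GX,\qquad X=2\operatorname{Re}(\bar w_0w_J),\qquad G=\frac{g_1g_3\cdots g_J}{\epsilon\,g_2g_4\cdots g_{J-1}}\Big|_{P_j=P}.$$
For general $K$ we have $1/G=\mathsf M(K-\varsigma P)$, where $\mathsf M$ is a monomial with exponents $\pm\frac12$ and total degree $-\frac32$. At our value of $K$, $1/G$ is a positive multiple of $1/\mathsf g(P/2)$, which is strictly convex.

Let $\alpha$ be the relative phase of $w_0+w_J$ and $w_0-w_J$. Then $X/2$ is conjugate to $\alpha$, and $K_0-2P=\sqrt{K_0^2-X^2}\cos\alpha$. For $0<K_0\le1$, the level curves with small $h_0>0$ are closed and lie near $X=0$. They cross $\psi=0$ transversally twice, once with $P$ near $0$ and once with $P$ near $K_0$. We start at the first crossing.

The actions are $K$, $K_0$ and $D$, the average of $X$ over $\alpha$. Expanding in $h_0$ gives
$$h_0=\frac D{\mathsf T}+O(D^3),\qquad\mathsf T(K,K_0)=\frac1{2\pi}\int_0^{2\pi}\mathsf M\Big(K-\varsigma K_0\frac{1-\cos\alpha}2\Big)d\alpha .$$
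The frequencies are $\varsigma_{jr}\partial_{K_{jr}}h_0$, $(\partial_{K_0}+\partial_D)h_0$ and $2\partial_Dh_0$.

The coefficient of $D^{3J}$ in the Hessian determinant of $h_0$ is a nonzero multiple of the bordered Hessian $\det\begin{pmatrix}\mathsf T''&\mathsf T'\\\mathsf T'^{\,t}&0\end{pmatrix}$. In the variables $\tilde K=K-\varsigma K_0/2$ and $K_0$,
$$\mathsf T=\mathsf M(\tilde K)+\tfrac1{16}K_0^2\,(\varsigma\cdot\nabla)^2\mathsf M(\tilde K)+O(K_0^4).$$
At $K_0=0$ the bordered Hessian of $\mathsf T$ is $\frac18(\varsigma\cdot\nabla)^2\mathsf M$ times that of $\mathsf M$. The first factor is positive by convexity. The second is nonzero because the exponents of $\mathsf M$ and their sum are nonzero.

By analyticity, the limit frequency map is nondegenerate for generic $(\lambda,K_0,D)$. Moreover, the advance of $\vartheta_0$ over one period,
$$\Xi=\pi\big(1-D\,\partial_{K_0}\log\mathsf T+O(D^3)\big),$$
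is not constant.

**Step 3: the multipliers.** Fix a large integer $N$. Solving the invariance equation in powers of $\epsilon$ gives a graph $z=z_\epsilon$ over the slow variables. It respects the symmetries and is invariant up to $O(\epsilon^N)$. For fixed $(K,K_0)$ the reduced flow on the graph is planar and reversible, so the orbits of Step 2 continue to closed orbits on it.

Linearize along such an orbit, writing $z-z_\epsilon=\sum a_\mu f_\mu$. In the coordinates (slow variables, $a$, $\bar a$), the linearized matrix is
$$i\epsilon^{-1}\mathsf g(\lambda P(t))\operatorname{diag}(0,\mathcal J,-\mathcal J)$$
plus a matrix that converges in $C^1$ as $\epsilon\to0$. The propagators are therefore bounded. One integration by parts shows that they are block diagonal up to $O(\epsilon)$. The blocks are the slow variables and the $J-1$ pairs $(a_\mu,\bar a_{-\mu})$.

On such a pair, the reduced monodromy is
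$$e^{i\mu\tau_\epsilon}M_\mu+O(\epsilon),\qquad\tau_\epsilon=\epsilon^{-1}\oint\mathsf g(\lambda P)\,dt .$$
Here $M_\mu$ is an invertible $2\times2$ matrix, analytic in $(\lambda,K_0,D)$.

We compute $M_\mu$ at $\lambda=0$. There the $O(1)$ term in the equation for $z$ vanishes. Hamilton's equations give $-i\dot b_l=\beta_lz_l$ for $l=1$ and $l=J-1$, with the real coefficients $\beta_l=|\partial_wb_l|^2-|\partial_{\bar w}b_l|^2$. The diagonal part of the linearized equation is thus
$$-i\dot a_\mu=\Big(\frac\mu\epsilon+\frac{\beta_1f_\mu(1)^2+\beta_{J-1}f_\mu(J-1)^2}\mu\Big)a_\mu ,$$
and there is no coupling to $\bar a$. The coefficient is real and odd in $\mu$, so $a_\mu$ and $\bar a_{-\mu}$ obey the same equation. After removing the phase $\vartheta_0$, the matrix $M_\mu$ is a multiple of $\operatorname{diag}(e^{-i\Xi},e^{i\Xi})$. Since $\Xi$ is not constant, every $M_\mu$ has distinct eigenvalues for generic $(\lambda,K_0,D)$.

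Fix generic $\lambda\in[\frac14,\frac12]$, $K_0\in[\frac12,1]$ and small $D>0$. Choose $\tau$ so that the eigenvalues of all the matrices $e^{i\mu\tau}M_\mu$ are distinct and nonreal. Since $\tau_\epsilon$ is continuous and tends to infinity, there is a sequence $\epsilon\to0$ along which $e^{i\mu\tau_\epsilon}\to e^{i\mu\tau}$ for all $\mu$.

**Step 4: exact orbits.** Pass to a subsequence along which the half-period propagators of the fast variables converge. Suppose the limit sent a nonzero real vector to a real vector. By reversibility the limiting monodromy would then have the eigenvalue $1$, which it does not. So the derivative in (R1) has a uniformly bounded inverse.

Within distance $\epsilon^C$ of the approximate orbit, the first two derivatives of the flow are $O(\epsilon^{-C})$, with $C$ independent of $N$. The implicit function theorem gives exact symmetric periodic orbits for $\xi$ in a complex ball of radius $\epsilon^{C'}$. They lie within $O(\epsilon^{N-C'})$ of the approximate ones. For large $N$, Cauchy's estimate shows that the derivative of the frequency map converges to that of Step 2. The multipliers converge as well. Hence (R1)–(R3) hold.

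Initially,
$$\sum_a|a|^{2s}|\zeta_a|^2\le C\big(\eta^{2s+1}+J^{1-(2s+1)/3}+P(0)\big)+O_{J,\eta}(\epsilon).$$
Since $s>1$, this is arbitrarily small if we choose $\eta,J,D,\epsilon$ in that order. After half a period the sum is at least $\frac14$. ∎

## 5. Rational chains without other resonances

For a *word*, meaning a finite list of elements of $\Lambda$, let $S_1$ be its sum and $S_3$ its sum of cubes. Two words are *equivalent* if they differ by reordering and by inserting or deleting pairs $(a,-a)$ and quintuples $\pm Q_j$. A word equivalent to the empty word is *balanced*.

The monomial in $\zeta$ given by a balanced word depends only on the reduced variables. Each $m_{jr}$ occurs in only one $Q_j$. Hence a balanced word of length at most $6$ either consists of opposite pairs or equals some $\pm Q_j$.

**Lemma 6.** *Fix $R$. The chain of Lemma 5 is a limit of rational chains for which the elements of $\Lambda$ are distinct and every word of length at most $R+1$ has the following properties.*

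*(i) If $S_1=0$, the word is balanced.*

*(ii) If $S_1=x+x'\ne0$ and $S_3=x^3+x'^3$ with $x,x'\in\mathbb Q$, then $x,x'\in\Lambda\cup\{0\}$.*

*Proof.* With $m+k=\alpha k$ and $m'+k=\beta n$, equation (9) becomes
$$k\big(\alpha\beta(\alpha-2)-1\big)=n(1-\alpha\beta^2).$$
This parametrizes chains by rational functions of $(n_0,\alpha_j,\beta_j)$. In this proof we allow the $n_j$ to have either sign. The chain of Lemma 5 is in the range of the parametrization, since there $\alpha\beta^2$ is close to $\frac12$.

Given a word, let $t$ be the least length of an equivalent word. The matrix of the $J$ linear relations $\sum_{a\in Q_j}a=0$ has at most one entry $1$ and one entry $-1$ in each column, and no other nonzero entries. It is therefore totally unimodular.

Maximize $S_1$ subject to these relations and to $|a|\le1$ for all labels $a$. This linear program and its dual have integer optimal solutions [S, Chapter 19], and the dual minimum is $t$. So the labels can be given values in $\{0,\pm1\}$ that satisfy the linear relations and give $S_1=t$. Since $a^3=a$ for these values, the cubic relations hold too, and $S_3=t$.

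This assignment is a limit of parametrized chains. To see this, proceed along the chain. Near each assigned quintuple we need a real solution with any prescribed nonzero first entry close to the assigned one.

- If the assigned first entry is nonzero, rescale.
- If it and another entry vanish, put $\eta$ and $-\eta$ in these two places.
- Otherwise the quintuple is $(0,1,1,-1,-1)$ up to order. Use $\pm(\eta,\,1+\tau-\frac\eta2,\,1-\tau-\frac\eta2,\,-1,-1)$ with a suitable $\tau\sim\sqrt{\eta/2}$.

The solutions with a given nonzero first entry form a smooth irreducible surface, an affine part of the Clebsch cubic. So the parametrized points are dense among its real points, which proves the claim.

It follows that $S_1$ is a nonzero rational function if $t\ge1$. If $t\ge3$, the rational function $3S_1(4S_3-S_1^3)$ takes values near $3t^2(4-t^2)<0$, so it is not a square.

We use Hilbert's irreducibility theorem in the following form [L, Chapter 9]: given finitely many nonsquares in $\mathbb Q(X_1,\dots,X_N)$, the rational points at which none of their values is a square are dense in $\mathbb R^N$. Choose such a point, avoiding the zeros of the finitely many functions $S_1$ with $t\ge1$. This gives (i) and distinctness.

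Under the hypothesis of (ii), $3S_1(4S_3-S_1^3)=9S_1^2(x-x')^2$ is a square, so $t\le2$. Two numbers with nonzero sum are determined by their sum and their sum of cubes. This proves (ii). ∎

## 6. High frequencies on a good torus

From now on $(u,\Phi,\Omega)$ is a fixed good torus. Estimates of functions refer to $\|\cdot\|_\sigma$, where $\sigma$ may be decreased finitely many times. Let $\langle\cdot\rangle_\theta$ denote the average in $\theta$. Put $V=V(u)$ and $G_0=\frac13\mathsf d^{-1}V$.

**Lemma 7.** *The frame can be chosen so that*
$$\phi_n=e^{inx}\big(1+G_0/n+O(n^{-2})\big),\qquad\Omega_n=n^3+O(|n|^{-3}).$$

*Proof.* Write $\phi_n=e^{inx}f$ and $\lambda=\Omega_n-n^3$. Both $f$ and $\lambda$ are bounded. Put
$$r=\mathsf df-\frac{Vf}{3n}=e^{G_0/n}\,\mathsf d\big(e^{-G_0/n}f\big).$$
Since $[u^2\phi_n]$ is exponentially small, the equation $\mathcal R=0$ gives
$$3n(n+\mathsf d)r=(\mathcal D+\lambda-\mathsf d^3)f+O(e^{-c|n|}). \tag{10}$$
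Thus $r=O(n^{-2})$. With $b=[f]$, we get $f=b+O(n^{-1})$, and then $r=(\mathcal D+\lambda)b/(3n^2)+O(n^{-3})$.

The identity $[e^{-G_0/n}r]=0$ now gives first $r=O(n^{-3})$, and then $[r]=n^{-1}[G_0r]+O(n^{-5})$. Taking the mean of (10), we obtain
$$(\mathcal D+\lambda)b=3n[G_0r]+O(n^{-3})=O(n^{-2}). \tag{11}$$

Since $\Phi^{-1}$ is bounded, some Fourier coefficient $b(\ell_n)$ is bounded below, with $\ell_n$ bounded and $\ell_n\cdot\mathbf n=0$. For large $n>0$, replace $\phi_n$ by $e^{-i\ell_n\cdot\theta}\phi_n/b(\ell_n)$ and $\Omega_n$ by $\Omega_n+\ell_n\cdot\omega$. Treat $-n$ symmetrically. The torus remains good, and now $\langle b\rangle_\theta=1$.

By (11) and the Diophantine condition, $\lambda=O(n^{-2})$ and $b=1+O(n^{-2})$. This gives the expansion of $f$. By (10), $r=(\mathcal D-\mathsf d^3)G_0/(3n^3)+O(n^{-4})$. Averaging (11) then gives
$$\lambda=n^{-2}\big\langle[G_0(\mathcal D-\mathsf d^3)G_0]\big\rangle_\theta+O(n^{-3}).$$
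The average vanishes by integration by parts. ∎

We record two consequences. First, $\phi_n\phi_{-n}=1+O(n^{-2})$. Second, let $G=\sum_rG_r(\theta)e^{irx}$ have mean zero and momentum of modulus at most $|n|/4$. Then
$$\mathsf d(G\phi_n)=\sum_{0<|r|\le|n|/2}(n+r)G_r\phi_{n+r}+O(\|G\|/|n|). \tag{12}$$
Indeed, $e^{irx}\phi_n=\phi_{n+r}+O(|r|n^{-2})$ in this range, and the other $G_r$ are exponentially small.

## 7. A normal form for the packet

Fix $R\ge7$. Let $\Lambda_0$ be a chain from Lemma 6, multiplied by a common denominator so that it is integral. Let $p$ be a large prime, and from now on put $\Lambda=p\Lambda_0\subset\mathcal N$ and $L=(\log p)^2$.

In this section and the next, $\lesssim$, $\gtrsim$ and $O(\cdot)$ allow powers of $\log p$. Constants may depend on the torus, on $\Lambda_0$ and on $R$.

**Lemma 8.** *Let $|\ell|\lesssim1$, let $S_1,S_3\in\mathbb Z$ with $|S_1|<p$, and let $j,k\in\{0\}\cup\mathcal E\cup\mathcal N$ satisfy $\pi_j=\pi_k+pS_1+\ell\cdot\mathbf n$. Then*
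$$\delta_0=\ell\cdot\omega+p^3S_3+\Omega_k-\Omega_j$$
*satisfies $|\delta_0|\gtrsim1$, except when $\ell=0$, $\pi_j^3=\pi_k^3+p^3S_3$, and either $j=k$ or $j,k\in p\mathbb Z$. Here $p\mathbb Z$ includes the index $0$ but not $\mathcal E$.*

*Proof.* We may assume that the integer $\Delta=p^3S_3+\pi_k^3-\pi_j^3$ satisfies $|\Delta|\lesssim1$.

Suppose that $|\pi_j|,|\pi_k|\ge p^{1/10}$. By Lemma 7, $\delta_0=\ell\cdot\omega+\Delta+O(p^{-3/10})$, which is $\gtrsim1$ in modulus unless $\ell=0$ and $\Delta=0$. In that case $S_1(3\pi_j\pi_k+p^2S_1^2)=p^2S_3$. So either $S_1=0$ and $j=k$, or $p$ divides both momenta.

Otherwise we may assume by symmetry that $|\pi_k|<p^{1/10}$. Write $\pi_j=pS_1+r$, with $|r|\le2p^{1/10}$. The integer $p^3S_3-\pi_j^3+r^3$ is a multiple of $p$ of size $O(p^{3/10})$, so it vanishes. Hence $p$ divides $3S_1r^2$. It follows that $S_1r=0$ and $S_3=S_1^3$.

If $S_1=0$, then $\delta_0$ is a divisor of the good torus unless $(\ell,j)=(0,k)$. If $S_1\ne0$, then $r=0$ and $\delta_0=\ell\cdot\omega+\Omega_k+O(p^{-3})$. The main term is a divisor unless $\ell=0$ and $k=0$. ∎

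Call the indices in $(\mathcal E\cup\mathcal N)\setminus\Lambda$ *free*. We use the following variables, collectively denoted by $z$:

- $y_1,\dots,y_d$, for the action indices;
- $\zeta_a$, for $a\in\Lambda$;
- one variable $z_k$ with a free index $k$, subject to $z_k^2=0$.

A monomial $z^\alpha$ has momentum $\pi_\alpha$ and frequency $\Omega_\alpha$, the sums of those of its variables. We often identify $\alpha$ with its monomial. We look for a polynomial
$$W=u+\sum_{1\le|\alpha|\le R}W_\alpha(\theta,x)z^\alpha,$$
where $W_\alpha$ has momentum $\pi_\alpha$ and the linear coefficients are the corresponding columns of $\Phi$. We also look for a vector field
$$\dot\theta=\omega+y+\Theta,\quad-i\dot y=Y,\quad-i\dot\zeta_a=\Omega_a\zeta_a+Z_a,\quad-i\dot z_k=(\Omega_k+\lambda_k)z_k, \tag{13}$$
where $\Theta,Y,Z_a,\lambda_k$ are polynomials in $(y,\zeta)$, along which $-i\dot W\approx X(W)$.

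Let $Z_\alpha$ be the vector of coefficients of $z^\alpha$ in $(\Theta,Y,Z_a,\lambda_kz_k)$. For $|\alpha|\ge2$ the equation is
$$(\mathcal D+\Omega_\alpha-\Omega)\Phi^{-1}W_\alpha+Z_\alpha=\Phi^{-1}F_\alpha,\qquad F_\alpha=-\mathsf dN_\alpha-T_\alpha. \tag{14}$$
Here $N_\alpha$ collects the terms of $N(W)$ with at least two factors of positive degree. The remaining terms of $-i\dot W$ form $T_\alpha$. They are of two types:

- $\partial_\theta W_\beta$, with $|\beta|\ge1$, times a coefficient of $y+\Theta$;
- $W_\beta Z_\gamma$, with $|\beta|,|\gamma|\ge2$ and $|\beta|+|\gamma|=|\alpha|+1$.

We solve (14) recursively for $|\ell|\le L$. The omitted tails are smaller than every power of $p$. Up to $O(p^{-3})$, the divisors are those of Lemma 8, with $k=0$ if $\alpha$ does not contain $z_k$. We divide in the nonexceptional cases and put the exceptional coefficients into $Z_\alpha$.

By Lemma 6, applied with $x=\pi_j/p$ and $x'=-\pi_k/p$, an exceptional coefficient arises only in three situations:

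- $\alpha$ contains $z_k$, the row is $k$, and the $\zeta$-word of $\alpha$ is balanced;
- $\alpha$ does not contain $z_k$, the row is in $\mathcal T$, and the word is balanced;
- $\alpha$ does not contain $z_k$, the row is $a\in\Lambda$, and the word together with $-a$ is balanced.

So the vector field does have the form (13), and $\Theta$, $Y$, $\zeta_{-a}Z_a$ and $\lambda_k$ contain only balanced monomials. The construction preserves reality and reversibility. In particular, $Y$ and $\sum_a\zeta_{-a}Z_a$ are odd under $\zeta_a\leftrightarrow\zeta_{-a}$. They therefore contain no monomial whose word consists of opposite pairs.

**Lemma 9.** *The following hold uniformly in the free index $k$.*

*(a) $\|W_\alpha\|+|Z_\alpha|\lesssim p^{(|\alpha|-3)_+}$. If $\pi_\alpha=0$ and $|\alpha|\ge4$, the bound improves to $p^{|\alpha|-4}$. There is $C_1$ such that, if $\alpha$ contains $z_k$ and $|\pi_k|\ge C_1p$, the first bound holds in the $\|\cdot\|^+$ norm of a column of momentum $\pi_k$.*

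*(b) If a variable $z_n$ has momentum $n\in p\mathbb Z\setminus\{0\}$, then $|Z_\alpha|\lesssim1/p$ for $\alpha=y_iz_n$ and for $\alpha=\zeta_a\zeta_{-a}z_n$.*

*(c) If $\alpha$ together with $-a$ forms one of the quintuples $\pm Q_j$, then its coefficient in $Z_a$ is $-24a+O(1)$, and $\|W_\alpha\|\lesssim1$.*

*(d) If $\alpha=\pm Q_j$, then $|Z_\alpha|\lesssim1$.*

*(e) If $k\in\mathcal E$, the coefficient of $\zeta_a\zeta_{-a}$ in $\lambda_k$ is independent of $a$ up to $O(1/p)$.*

*Proof.* Call a momentum *low* if its modulus is at most $L^2$. In row $j$ of (14) we have $\pi_j=\pi_\alpha+r$ with $|r|\le CL$. Let $\Delta$ be the sum of the cubes of the momenta in $\alpha$, minus $\pi_j^3$. The divisor is within $CL$ of $\Delta$. We use three facts.

1. We always have $\|W_\alpha\|+|Z_\alpha|\lesssim\|F_\alpha\|$. A row with $|\Delta|\ge L^2$ gains a factor $1/|\Delta|$.
2. The mean of a function of momentum $P$ is exponentially small in $|P|$. It is negligible unless $P$ is low.
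3. Let $\alpha=z_n\beta$ with $|n|\ge L^{10}$, where $\beta$ is $\zeta_a\zeta_{-a}$ or a product of at most two low variables. Then a term $\mathsf d(G\phi_n)$ in $F_\alpha$ with $[G]=0$ contributes $O(\|G\|/|n|)$. This follows from (12), because the rows $n+r$ with $r\ne0$ have $|\Delta|\gtrsim n^2$.

**Degree two.** We have
$$N''(u)(h_1,h_2)=(2\kappa+12u^2)h_1h_2-12[u^2h_1]h_2-12[u^2h_2]h_1-24[uh_1h_2]u .$$
For $\alpha=\zeta_a\zeta_{-a}$ this gives $F_\alpha=-12\,\mathsf d(u^2)+O(p^{-2})$, and $\Omega_\alpha=0$. So $W_\alpha$ and $Z_\alpha$ are $O(1)$ and are independent of $a$ up to $O(p^{-2})$.

For every other quadratic monomial, with momenta $|m|\le|n|$, we claim that
$$\|W_\alpha\|+|Z_\alpha|\lesssim\frac1{\langle m\rangle\langle n\rangle}. \tag{15}$$
This is trivial if $|n|\le L^{10}$. If $m$ is low, it follows from facts 2 and 3 and from $\partial_\theta\phi_n=O(1/n)$. In the remaining case one momentum lies in $\Lambda$, and $m+n\ne0$. Then $\Delta$ differs from $-3mn(m+n)$ by at most $CL(|m+n|+L)^2$, so $|\Delta|\ge|mn(m+n)|$. Since $\|F_\alpha\|\lesssim|m+n|$, (15) follows.

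**Degree three.** Here $\|N_\alpha\|,\|T_\alpha\|\lesssim1$. There are three cases.

*Case 1: $\alpha=z_n\beta$, with $\beta$ as in fact 3.* We may assume that $|n|\ge L^{10}$. If $\beta$ consists of low variables, the terms of $\mathsf dN_\alpha$ not covered by facts 2 and 3 contain a quadratic coefficient of size $O(1/n)$. So the bound $O(1)$ holds.

Now let $\beta=\zeta_a\zeta_{-a}$. Then $T_\alpha=O(1/n)$, because $Y$ has no term $\zeta_a\zeta_{-a}$. The terms of $\mathsf dN_\alpha$ that contain a coefficient covered by (15) are $O(1/p)$. The other terms are covered by facts 2 and 3, except for multiples of
$$[u\,\phi_{-b}\phi_n]\,\mathsf d\phi_b,\qquad b=\pm a .$$
If $n=b$, this term is $O(1/p)$, because $[u]=0$ and $\phi_b\phi_{-b}=1+O(p^{-2})$. If $n-b$ is not low, it is negligible. If $n-b$ is low and nonzero, we use $\mathsf d\phi_b=b\phi_b+O(1)$ and the bound $|\Delta|\gtrsim p^2$ in row $b$. The contribution is then $O(1)$. This last situation cannot occur when $n\in p\mathbb Z$. Together with (15), this proves (b).

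*Case 2: $\alpha=y_i\zeta_az_k$, with $\pi_k$ not low.* The values of $\Delta$ are those found in degree two, and they compensate for $\mathsf d$.

*Case 3: $\alpha=\zeta_a\zeta_bz_n$, with $(a+b)(a+n)(b+n)\ne0$.* It suffices to show that $|\Delta|\gtrsim\max(p,|n|)$. The number $\Delta$ differs from $-3(a+b)(a+n)(b+n)$ by at most $CL\max(p,|n|)^2$. This settles the case $|n|\ge C_1p$. It also settles the case in which $a\ne b$ and neither $a+n$ nor $b+n$ is low.

Put $t=a+n\ne0$. If $a\ne b$ and $t$ is low, put $t'=t+r$. Then
$$\Delta=3(a^2t-b^2t')-3(at^2+bt'^2)+t^3-t'^3 .$$
The first bracket is a multiple of $p^2$. If it vanishes, the second equals $at^2(1+a^3/b^3)$, which is a nonzero multiple of $p$. If $b+n$ is low, exchange $a$ and $b$.

If $a=b$, then
$$4\Delta+r^3=-3(2a+r)\big((2t+r)^2+2ar\big).$$
The last factor is a nonzero integer. This is clear for $r=0$, and for $r\ne0$ the prime $p$ divides $2ar$ exactly once. So $|\Delta|\gtrsim p$ in all cases.

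**Higher degrees.** Let $|\alpha|\ge4$. By induction, $\|N_\alpha\|,\|T_\alpha\|\lesssim p^{|\alpha|-4}$. If $z_k$ is absent or $|\pi_k|\le C_1p$, the operator $\mathsf d$ costs at most $p$. It costs nothing if $\pi_\alpha=0$.

If $z_k$ is present and $|\pi_k|\ge C_1p$, we run the induction in the weighted norms, starting from degree one. The coefficients of $V(W)$ have mean zero, and the mean terms containing $z_k$ are exponentially small. So (3) gives $\|F_\alpha\|^-\lesssim p^{(|\alpha|-3)_+}$. Rows with $\pi_j\ne\pi_k$ have $|\Delta|\gtrsim\pi_k^2$ if $C_1$ is large; here we use that $S_1=0$ implies $S_3=0$. Hence $\|W_\alpha\|^++|Z_\alpha|\lesssim\|F_\alpha\|^-$. This completes the proof of (a).

**Parts (c)–(e).** In (c), the submonomials of degrees two and three have $S_3\ne S_1^3$. Their coefficients in $W$ are therefore $O(p^{-2})$, and their coefficients in $Z$ vanish. The fourth derivative of $N$ then gives $F_\alpha=-24a\phi_a+O(1)$, which proves (c).

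In (d), $\pi_\alpha=0$ and $N_\alpha=O(1)$ by (a) and (c). Also
$$T_\alpha=\sum_{a\in\alpha}(24a+O(1))\,W_{\zeta_a\zeta_{-a}} .$$
This is $O(1)$, because $\sum_{a\in\alpha}a=0$ and $W_{\zeta_a\zeta_{-a}}$ is independent of $a$ up to $O(p^{-2})$.

In (e), the operator in (14) does not depend on $a$. Neither does $F_\alpha$, up to $O(1/p)$, by the degree-two results and $\phi_a\phi_{-a}=1+O(p^{-2})$. ∎

## 8. The new torus

We now prove Proposition 3. The choices are made in the following order.

1. Choose a chain and a regular orbit from Lemma 5, with a large growth factor.
2. Choose $R$ large.
3. Choose $\Lambda_0$ from Lemma 6, close enough to the original chain that the regular orbit and its growth persist. Clearing denominators only rescales time in (8).
4. Choose $c_0$ so that $c_0(\sum_{\Lambda_0}|a|^{2s}|\zeta_a|^2)^{1/2}$ equals $\delta/2$ initially. By the first choice, we can arrange that it exceeds $M+1+\max_\theta\|u(\theta)\|_{H^s}$ later.
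5. Let the prime $p$ tend to infinity.

Put
$$A=c_0p^{-s},\qquad\varepsilon=pA,\qquad\nu=pA^3,\qquad\rho=p^3A^4 .$$
Since $1<s<4/3$, there is $\eta=\eta(s)>0$ with $p^{-1/3+2\eta}\le\varepsilon\le p^{-2\eta}$. In this section $o(X)$ denotes a quantity bounded by $Cp^{-\eta}X$. We have $A^2=o(\rho)$ and $\nu\le\rho\le A$.

### 8.1. The reduced vector field

On the complex domain $|y|\le C\rho$, $|\zeta|\le CA$, we claim that
$$(\Omega_a-a^3)\zeta_a+Z_a=-a\,\partial_{\zeta_{-a}}\mathcal H+o(\nu A), \tag{16}$$
$$\Theta=o(\rho),\qquad Y=o(\nu^2),\qquad\frac d{dt}\sum_a\zeta_a\zeta_{-a}=o(\nu^2), \tag{17}$$
$$\lambda_k=c_k\cdot y+\sum_ac_{ka}\zeta_a\zeta_{-a}+o(\nu),\qquad|c_k|,|c_{ka}|\lesssim1. \tag{18}$$

For (16), Lemmas 7 and 9 bound the errors relative to $\nu A$ as follows.

| Term | Relative size |
|---|---|
| $(\Omega_a-a^3)\zeta_a$ | $1/(p\varepsilon^3)$ |
| $y\zeta_a$ | $\varepsilon$ |
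| $\zeta_b\zeta_{-b}\zeta_a$ | $1/(p\varepsilon)$ |
| other terms of degree at most $4$ that contain $y$ | $\varepsilon^3$ |
| the error in Lemma 9(c) | $1/p$ |
| terms of degree at least $5$ | $\varepsilon$ |

The first line is where $s<4/3$ is needed.

For (17), we have $\Theta=O(A^2)$. The other two expressions contain only balanced words that do not consist of opposite pairs. Their terms of degree five are $O(A^5)$, by Lemma 9(c) and (d) and because each $Q_j$ sums to zero. Their terms of degree six contain $y$ and are $O(p^2\rho A^5)$. All higher terms are $O(p^3A^7)$. Each of these is $o(\nu^2)$.

In (18), the omitted terms are $O(\rho^2+pA^2\rho+p^2A^4)=o(\nu)$. We also record three special cases.

- If $k\in\mathcal N$, the coefficients in (18) are real.
- If $k\in\mathcal E$, we may take $c_{ka}$ independent of $a$, by Lemma 9(e).
- If $k\in\mathcal N\cap p\mathbb Z$, then $\lambda_k=o(\nu)$, by Lemma 9(b).

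### 8.2. Approximate tori

Use the variables $y/\rho$ and $e^{-ia^3t}\zeta_a/A$, and the time $\nu t$. Since the monomials are balanced, the equations for $(y,\zeta)$ descend to an autonomous reversible system for $y/\rho$ and the reduced variables of Section 4. By (16) and (17), this system is an analytic $o(1)$ perturbation of (8) for $\Lambda_0$, together with $\dot y=0$.

By (R1), it has a family of symmetric periodic orbits, parametrized by $(y(0)/\rho,\xi)$ in a fixed complex ball. Let $\varphi$ be the phase along these orbits, and let $\omega_\varphi\asymp\nu$ be its frequency in the original time.

Each orbit lifts to an invariant torus of (13) with $z_k=0$, of dimension $d'=d+3J+2$. On this torus,
$$\theta=\theta^0+\beta(\varphi),\qquad\vartheta=\vartheta^0+\tilde\beta(\varphi),$$
where $\theta'=(\theta^0,\vartheta^0,\varphi)$ rotates uniformly. The functions $\beta$ and $\tilde\beta$ are odd. On a fixed complex strip, $|\beta|\le C\rho/\nu\le p$ and $|\tilde\beta|\le C$.

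With $m_{jr}$ and $n_0$ taken from $\Lambda_0$, the new wave vector is $\mathbf n'=(\mathbf n,pm_{jr},pn_0,0)$. The new frequency $\omega'=(\omega^0,\omega^1)$ is
$$\omega^0=\omega+y(0)+o(\rho),\qquad\omega^1=\big((pm_{jr})^3,(pn_0)^3,0\big)+\nu\big(\omega_{\rm res}(\xi)+o(1)\big).$$
By (R2) and Cauchy's estimates, we may use $\omega'$ as the parameter, in a polydisc with radii $c\rho$ for $\omega^0$ and $c\nu$ for $\omega^1$.

Let $u'$ be $W|_{z_k=0}$ evaluated on the torus. Put $\mathcal N'=\mathcal N\setminus\Lambda$ and $\mathcal E'=\mathcal E\cup\mathcal E_{\rm new}$, where $\mathcal E_{\rm new}$ labels the $2J-2$ multipliers that continue those of (R3). The new frame $\Phi'$ has the following columns.

**Tangential columns.** These are $-i\partial_{\theta'}u'$ and $\partial_{\omega'}u'$.

**Columns in $\mathcal E_{\rm new}$.** Write the multiplier as $\exp(2\pi i\Omega'_k/\omega_\varphi)$, with $|\operatorname{Re}\Omega_k'|<\omega_\varphi/2$. The corresponding Floquet solution lifts uniquely to the angle variables, because the multiplier is not $1$. The column is the image of its periodic part under the differential of $W$. These exponents are distinct, and they are permuted by negation and by conjugation. We normalize the columns holomorphically and compatibly with these two involutions.

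**Free columns.** Let $\langle\lambda_k\rangle$ be the average of $\lambda_k$ over $\varphi$, and put
$$\Omega_k'=\Omega_k+\langle\lambda_k\rangle,\qquad\phi_k'=e^{i\beta_k(\varphi)}\partial_{z_k}W,\qquad\omega_\varphi\beta_k'=\lambda_k-\langle\lambda_k\rangle,\quad\beta_k(0)=0 .$$
By (18), $|\beta_k|\le p$ on a fixed complex strip. For real arguments, $\operatorname{Im}\beta_k=o(1)$. For $k\in\mathcal N'$ this holds because the coefficients in (18) are real. For $k\in\mathcal E$ it holds because, by (17), $y$ and $\sum\zeta_a\zeta_{-a}$ oscillate by only $o(\nu)$.

All these constructions respect reality and reversibility.

### 8.3. Verification of (5)

Restrict to $|\operatorname{Im}\varphi|\le p^{-2}$ and $|\operatorname{Im}\omega'|\le\nu p^{-2}$. There $|\operatorname{Im}\beta|\le C/p$ and $|\operatorname{Im}\beta_k|\le1$. Take the width $\sigma'=p^{-3}$. Then $\|e^{\pm i\beta_k}\|_{\sigma'}\le Cp^2$. A term $e^{i\ell\cdot\theta}(y,\zeta)^\alpha$, evaluated on the torus, has norm at most $Cp^2e^{C|\ell|/p}(CA)^{|\alpha|}$.

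Let $\Psi$ be the matrix with columns $-i\partial_\theta W$, $\partial_yW$, $\partial_\zeta W$ and all the $\partial_{z_k}W$, taken at $z_k=0$. Measure it by summing the norms of its Taylor coefficients with weights $(CA)^{|\alpha|}$. By Lemma 9(a), $\|\Psi-\Phi\|\lesssim A$ and $\|\Psi\|^+\le p^C$. The Neumann series and (3) give $\|\Psi^{-1}\|^+\le p^C$.

The frame $\Phi'$ is $\Psi$, evaluated on the torus, times a block diagonal matrix. The blocks are the scalars $e^{i\beta_k}$ and one finite block. We check that the finite block and its inverse are $O(p^C)$.

In the coordinates $(\theta,\vartheta,y/\rho,\text{reduced variables})$, the columns $\partial_{\theta^0}$ and $\partial_{\vartheta^0}$ are the coordinate vectors of the angles. Multiply the columns $\partial_{\omega^0}$ and $\partial_{\omega^1}$ by $\rho$ and $\nu$. The projections of the remaining columns to the other coordinates then converge as $p\to\infty$. Their limits are:

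- the flow direction;
- the $d'$ derivatives of the family of periodic orbits;
- the $2J-2$ Floquet vectors.

These form a basis by (R1)–(R3). So the block is triangular, with entries $O(p^C)$ and uniformly invertible diagonal blocks, which proves the claim.

The defect $-i\dot W-X(W)$ consists of the tails $|\ell|>L$ and of terms of degree $m>R$. The proof of Lemma 9(a) bounds the coefficients of the latter by $O(p^{m-3})$, using the norm $\|\cdot\|^-$ when $|\pi_k|\ge C_1p$. The part of the defect without $z_k$ gives $E'$. Its derivatives give the errors of the tangential columns and of the columns in $\mathcal E_{\rm new}$. The part linear in $z_k$ gives the errors of the free columns. Therefore
$$\|u'\|^+,\ \|\Phi'^{\pm1}\|^+\le p^C,\qquad\|E'\|^-,\ \|\mathcal R'\|^-\le p^C\varepsilon^R .$$
The exponents $C$ do not depend on $R$, and neither does $d'$. So (5) holds with $B=p^{C}$, provided that $R$ was chosen large enough.

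### 8.4. Verification of (6)

Cauchy's estimates give the following bounds.

- For free $k$, we have $|\Omega_k'-\Omega_k|\lesssim\rho$, $|\partial_{\omega^0}\Omega_k'|\lesssim1$ and $|\partial_{\omega^1}\Omega_k'|\lesssim p\varepsilon$.
- For $k\in\mathcal N'\cap p\mathbb Z$, we have $\partial_{\omega^1}\Omega_k'=o(1)$.
- For $k\in\mathcal E_{\rm new}$, we have $|\Omega_k'|\le C\nu$, $|\partial_{\omega^0}\Omega_k'|\le1$ and $|\partial_{\omega^1}\Omega_k'|\le C_0$.

The constant $C_0$ depends only on the original regular orbit. So we may assume that $R\ge(3J+2)(2C_0+1)$.

The divisors $\ell\cdot\omega'-r$, and those with $j=k$, have gradient $\ell\ne0$. It remains to consider
$$\delta=\ell^0\cdot\omega^0+\ell^1\cdot\omega^1+\Omega'_k-\Omega'_j,\qquad j\ne k .$$
If $|\ell^0|$ exceeds a suitable power of $\log p$, or if $|\ell^1|\ge p^{1-\eta}$, then $|\nabla\delta|_\infty\ge1$.

Otherwise, $\ell^1$ defines a word in the letters $\pm m_{jr}$ and $\pm n_0$ of $\Lambda_0$, with $|S_1|<p$. Replace any index in $\mathcal E_{\rm new}$ by $0$. Then $\delta=\delta_0+O(\rho+p\nu)=\delta_0+O(1/p)$, with $\delta_0$ as in Lemma 8. So $|\delta|\gtrsim1$ unless
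$$\ell^0=0,\qquad\pi_j^3=\pi_k^3+p^3S_3,\qquad j,k\in\{0\}\cup\mathcal E_{\rm new}\cup(\mathcal N'\cap p\mathbb Z).$$

Assume these conditions. If neither index is in $\mathcal E_{\rm new}$, then $\pi_j\ne\pi_k$. Hence $\ell^1\ne0$ and $|\nabla\delta|_\infty\ge\frac12$.

If one index is in $\mathcal E_{\rm new}$, then $|\nabla\delta|_\infty\ge1$ unless $|\ell^1|_\infty\le2C_0+1$. In that case Lemma 6 applies to the word. The other index has momentum $\pm pS_1$, and $S_3=S_1^3$. Since $\mathcal N'$ does not meet $\Lambda$, Lemma 6(ii) forces $S_1=0$. So the word is balanced. It contains none of $\pm n_1,\dots,\pm n_J$ and no opposite pair, so it is empty. Thus
$$\delta=r\omega_\varphi+\Omega_k'-\Omega_j',\qquad r\in\mathbb Z,\quad j\ne k\in\{0\}\cup\mathcal E_{\rm new},$$
and $|\delta|\ge c\nu$ by (R3). This proves (6).

### 8.5. Conclusion

Apply Proposition 4 with $b>2s$. It gives a good torus within $B^{-b}$ of $u'$ in the norm $\|\cdot\|^+_{1/(2B)}$. Since $|\mathbf n'|\le B$, the difference is $O(B^{2s-b})$ in $H^s$, uniformly in $\theta'$.

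By Lemmas 7 and 9,
$$\Big\|u'(\theta')-u(\theta)-\sum_{a\in\Lambda}\zeta_ae^{iax}\Big\|_{H^s}\lesssim\rho+p^s\Big(\frac Ap+A^2\Big)\longrightarrow0 .$$
At $\theta'=0$ we have $\theta=0$, and the $H^s$ norm of the packet tends to $\delta/2$. At a suitable value of $\varphi$, its limit exceeds $M+1+\max_\theta\|u(\theta)\|_{H^s}$. This proves Proposition 3, and with it Theorem 1. ∎

*Proof of Theorem 2.* Apply the same construction once, to the zero torus with $\kappa=0$. There are no variables $\theta$ or $y$, the set $\mathcal E$ is empty, and $\Omega_n=n^3$. All coefficients of degrees two and three vanish. So (16) holds, and $\lambda_k=o(\nu)$ for every free $k$, as soon as $\varepsilon\le p^{-2\eta}$.

The lower bound on $\varepsilon$ was used only for terms that are now absent, and (17) is no longer needed. Hence the construction works for every $s>1$, with $B=p^{C(s)}$. The resulting good torus gives the required solution. ∎
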